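\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Edge Universality to All Orders\\ in Wigner Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

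\begin{abstract}
We prove a uniform asymptotic expansion for the joint distribution function of the $k$ largest eigenvalues of an $N\times N$ hermitian or real symmetric Wigner matrix. Its terms are derivatives of the Tracy--Widom law with polynomial coefficients. The entries may be discrete. For every $D>0$ the expansion holds with error $O(N^{-D})$ if the entries have tails $O(t^{-4-2D})$. For identically distributed off-diagonal entries this condition is necessary. In particular, when the tails are $O(t^{-16/3})$, an explicit shift of the edge gives the optimal rate of convergence $N^{-2/3}$.
\end{abstract}

\section{Introduction and Formulation of the Results}

We ask how accurately the Tracy--Widom laws describe the largest eigenvalues of a Wigner matrix of finite size. There are two symmetry classes, labelled as usual by $\beta$.

\subsection{Hermitian Matrices ($\beta=2$)}

Let $H=(x_{ij}/\sqrt N)$ be an $N\times N$ hermitian matrix and let $D>0$. Our assumptions are:

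\noindent(i) the variables $x_{ij}$, $i\le j$, are independent and centered;

\noindent(ii) $\E|x_{ij}|^2=1$ and $\E x_{ij}^2=0$ for $i<j$;

\noindent(iii) for all $i\le j$ and $t>0$,
\begin{equation}\label{tail}
\Prob(|x_{ij}|>t)\le C_0\,t^{-4-2D}.
\end{equation}

\subsection{Real Symmetric Matrices ($\beta=1$)}

Here the entries are real. We keep (i) and (iii), and (ii) becomes $\E x_{ij}^2=1$ for $i<j$.

In both classes the laws of the entries may depend on $i,j,N$. We speak of the \emph{i.i.d.\ case} if there is one law above the diagonal and one on the diagonal, neither depending on $N$.

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues and put $\theta_j=N^{2/3}(\lambda_j-2)$. We write $W$ for the G.O.E. or G.U.E. matrix, whose density is proportional to $\exp(-\beta N\Tr W^2/4)$. The integer $k$ is fixed throughout, and $s=(s_1,\dots,s_k)$ satisfies $s_1\ge\dots\ge s_k$, which is no loss of generality. The functions
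\[
F_N(s)=\Prob\big(\theta_i(W)\le s_i,\ i\le k\big)
\]
converge to the joint Tracy--Widom distribution function $F(s)$ \cite{TW1,TW2,Fo}.

Soshnikov \cite{So} proved that the limit is the same for all Wigner matrices with symmetric sub-Gaussian entries. (His matrices are $H/2$.) The symmetry assumption was weakened by Tao and Vu \cite{TV} and removed by Erd\H os, Yau and Yin \cite{EYY}. Lee and Yin \cite{LY} showed that in the i.i.d.\ case the limit is $F$ exactly when $t^4\Prob(|x_{12}|>t)\to0$.

Less is known about the error. For Gaussian matrices and $k=1$, Johnstone and Ma \cite{JM} obtained the rate $N^{-2/3}$, with $N$ even in the real case. Choup \cite{Ch} found the first correction for the G.U.E. Bornemann \cite{Bor} expressed the first ten corrections for the G.U.E. through derivatives of $F$, and derived the analogous formulas for the G.O.E. from unproved hypotheses. Unitary invariant ensembles are treated in \cite{LMZ}.

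For non-Gaussian Wigner matrices Bourgade \cite{Bou} proved the rate $N^{-2/9+o(1)}$. The best rate we know of is $N^{-1/3+o(1)}$, due to Schnelli and Xu \cite{SX}, for $k=1$ and entries with all moments bounded. Simulations by Forrester and Trinh \cite{FT} suggest that recentering can speed up the convergence, and Schnelli and Xu expected the right centering to involve the fourth moment. We confirm this, obtain all further corrections, and determine the tail condition needed for each order of accuracy.

Let $\cA$ be the algebra generated by the operators
\[
\ell_p=\sum_{i=1}^k s_i^p\,\frac{\partial}{\partial s_i},\qquad p=0,1,2,\dots
\]
Here $\ell_p$ is the derivative along the flow $\dot s_i=s_i^p$, which preserves the order of the coordinates. We shall see that $\cD F$ exists and is bounded for every $\cD\in\cA$. Put
\begin{gather*}
\kappa_2=\frac1N\sum_i\E x_{ii}^2-\frac2\beta,\qquad
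\kappa_3=\frac1N\sum_i\E x_{ii}^3,\\
\kappa_4=\frac1{N(N-1)}\sum_{i\ne j}\E|x_{ij}|^4-1-\frac2\beta,\qquad
\mu=\kappa_2+\kappa_4+\frac12-\frac1\beta .
\end{gather*}

\subsection*{Main Result}

{\it
{\rm a)} Let $D>0$ and assume {\rm(i)--(iii)}. There are operators $\cD_j\in\cA$ such that, uniformly in $s$,
\begin{multline}\label{main}
\Prob\Big(N^{2/3}\Big(\lambda_i-2-\frac\mu N\Big)\le s_i,\ i\le k\Big)\\
=F(s)+\sum_{4\le j<6D}N^{-j/6}\,\cD_jF(s)+O(N^{-D}).
\end{multline}
The constant depends only on $k,D,C_0$. Each $\cD_j$ is a linear combination of finitely many fixed products of the $\ell_p$. Its coefficients are bounded and are determined by the moments of the entries. In the i.i.d.\ case they do not depend on $N$. The first two operators are
\begin{equation}\label{D45}
\cD_4=\frac1{20}\,\ell_2+\Big(\frac{\kappa_2}2+\kappa_4-\frac3{20\beta}\Big)\ell_0^2,
\qquad \cD_5=-\kappa_3\,\ell_0 .
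\end{equation}

{\rm b)} Conversely, consider the i.i.d.\ case under {\rm(i)} and {\rm(ii)}. If \eqref{main} holds for $k=1$ with some constant $\mu$ and some fixed $\cD_j\in\cA$, then $\Prob(|x_{12}|>t)=O(t^{-4-2D})$.
}

\medskip
For $D\le2/3$ the sum in \eqref{main} is empty. This gives a quantitative form of the criterion of Lee and Yin.

\begin{corollary}
Let $0<D\le2/3$, and consider the i.i.d.\ case under {\rm(i)} and {\rm(ii)}, with diagonal entries satisfying \eqref{tail}. The Kolmogorov distance between $N^{2/3}(\lambda_1-2-\mu/N)$ and the Tracy--Widom law is $O(N^{-D})$ for some constant $\mu$ if and only if $\Prob(|x_{12}|>t)=O(t^{-4-2D})$.
\end{corollary}

\begin{corollary}\label{cor:opt}
Assume {\rm(i)--(iii)} with $D>2/3$. There is $c>0$ such that, for large $N$, every increasing affine function of $\lambda_1$ is at Kolmogorov distance at least $cN^{-2/3}$ from the Tracy--Widom law.
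\end{corollary}

\noindent{\it Remarks}
\begin{enumerate}
\item If all moments are bounded, as in \cite{So} and \cite{SX}, then \eqref{main} holds for every $D$. Without the shift, the error is of exact order $N^{-1/3}$ whenever $\mu$ stays away from $0$.

\item The classical Edgeworth expansion of a distribution function fails for lattice variables. No such restriction arises here. For a symmetric matrix of independent uniform signs,
\[
\Prob\Big(N^{2/3}\Big(\lambda_1-2+\frac7{2N}\Big)\le s\Big)
=F(s)+\frac{s^2F'(s)-53F''(s)}{20\,N^{2/3}}+O(N^{-1}).
\]

\item For $H=W$ and $k=1$, formula \eqref{D45} agrees with \cite{Bor}. It proves the first correction predicted there for the G.O.E. We do not address the finer prediction that, in the scaling of \cite{Bor}, only powers of $N^{-2/3}$ occur.

\item A shift of the edge by the fourth cumulant is known for sparse matrices \cite{LS}. A correction depending on the fourth moment was found at the hard edge in \cite{EGP}.
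\end{enumerate}

The proof treats $H$ as if it were $W+Y$, where $Y$ is a formal random matrix whose cumulants are those of $H$ minus those of $W$. The distribution function of the largest eigenvalues of $W+Y$ is expanded in traces of powers of $Y(1-Y)^{-1}$, and their formal expectations are computed by counting closed paths. For smooth statistics this procedure is justified by resolvent estimates.

The main difficulty is to pass from smooth statistics to indicators. We show that the expectation of an indicator smoothed on scale $\sigma$ is a polynomial in $\sigma$, up to an arbitrarily small power of $N$. It can therefore be extrapolated from fairly large $\sigma$ to $\sigma=0$. On fine scales this requires a substitute for Cram\'er's condition, which we extract from the nonlinear dependence of the eigenvalues on the entries.

Several tools come from earlier work. Resolvent comparison at the edge goes back to \cite{EYY}, the cutoff of the entries follows \cite{LY}, and interpolation by mixtures is taken from \cite{KY}. Our extrapolation from matrices with a Gaussian component is a relative of the reverse heat flow of \cite{EPRSY}. Lemma \ref{lem:cf} adapts a decoupling method used for subgraph counts in \cite{Be,SS}. The identities in Lemma \ref{lem:vir} are Virasoro constraints \cite{AvM}. Equations related to \eqref{spike} appear in \cite{BV,Ru}.

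In \S2 we treat smooth statistics and formulate Theorem \ref{thm:sharp}, which removes the smoothing. Matrices with a Gaussian component are studied in \S3, and Theorem \ref{thm:sharp} is proved in \S4. In \S5 we derive the expansions for the Gaussian ensembles. The main result is proved in \S6.

\section{Smooth Statistics of Truncated Matrices}

A quantity is \emph{negligible} if it is $O(N^{-C})$ for every $C$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $\Prob(|X|>N^\delta Y)$ is negligible for every $\delta>0$. The random variables whose expectations we take have moments bounded by powers of $N$, so events of negligible probability can be discarded. The letter $\Gamma$ denotes an arbitrarily large fixed number. We fix $0<\eps\le1/30$.

\begin{definition}
A matrix $H=(h_{ij})$ is \emph{truncated} if the variables $\sqrt Nh_{ij}$ satisfy (i) and (ii), $\E|h_{ij}|^4\le CN^{-2}$, and $\Prob(|h_{ij}|>t)\le Ce^{-Nt^2/C}$ for $t\ge CN^{-\eps}$. It is \emph{light} if, in addition, all moments of $\sqrt Nh_{ij}$ are bounded and its diagonal is distributed as that of $W$.
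\end{definition}

All estimates are uniform over truncated matrices with given constants. Such a matrix satisfies $\E|h_{ij}|^p\le C_pw_p$, where
\[
w_p=N^{-p/2}\quad(p\le4),\qquad w_p=N^{-2-\eps(p-4)}\quad(p\ge4).
\]
Note that $w_pw_{p'}\le w_{p+p'}$ and $w_p\le N^{-\eps p}$.

We regard the entry at a position $e=(i,j)$, $i\le j$, as a real vector, and write $\nabla_e$ for the gradient in it. Let $H^0,H^1$ be truncated, with entry laws $\nu^0_e,\nu^1_e$. Their \emph{mixture} $H^u$ has independent entries with laws $\nu^u_e=(1-u)\nu^0_e+u\nu^1_e$. It is truncated. So is
\[
H_\tau=\tau H+\sqrt{1-\tau^2}\,W,\qquad 0\le\tau\le1,
\]
where $H$ is truncated and independent of $W$.

For each truncated $H$ there is a light $H^\circ$ whose off-diagonal entries have the same moments up to order three. To construct it, perturb the uniform density on a cube in $\mathbb R^\beta$ by a cubic polynomial orthogonal to all polynomials of lower degree. This gives a bounded variable with the required covariance and any sufficiently small third moments. Now multiply it by $K$ with probability $K^{-2}$, and by $0$ otherwise. The covariance is unchanged and the third moments are multiplied by $K$.

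Let $G(z)=(H-z)^{-1}$, $\cE(z)=G(z)+1$ and $z_0=2+iN^{-2/3}$. Let $m_{sc}$ be the Stieltjes transform of the semicircle law, so that $m_{sc}(z_0)=-1+O(N^{-1/3})$. We use two known results. The first is a special case of the isotropic local law \cite[Theorem 2.12]{BEKYY}. If $H$ is light and $x,y$ are deterministic unit vectors, then
\begin{equation}\label{iso}
\langle x,(G(z)-m_{sc}(z))y\rangle\prec N^{-1/3},\qquad z=2+i\eta,\quad N^{-2/3}\le\eta\le1 .
\end{equation}
(For $\beta=1$ that theorem is applied to $(1+1/N)^{-1/2}H$.) The second is that $\theta_j(W)\prec1$ for fixed $j$ \cite[Theorem 2.2]{EYY}.

For any hermitian matrix and $\Im z'>0$, the identity $G(z)-G(z')=(z-z')G(z)G(z')$ and the spectral theorem give
\begin{multline}\label{det}
|\langle x,(G(z)-G(z'))y\rangle|\\
\le\frac{|z-z'|}{\Im z'}\Big(1+\frac{|z-z'|}{\dist(z,\spec H)}\Big)
\sqrt{\Im\langle x,G(z')x\rangle\,\Im\langle y,G(z')y\rangle}.
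\end{multline}

For real matrices the next lemma follows from \cite{LY}. We give a short proof for both classes.

\begin{lemma}\label{lem:local}
If $H$ is truncated, then $\cE_{ij}(z_0)\prec N^{-\eps}$ and $\Im G_{ii}(z_0)\prec N^{-1/3}$. These bounds hold simultaneously for all matrices obtained by changing one entry of $H$ by $O(N^{-\eps})$.
\end{lemma}

\begin{proof}
Let $H^u$ be the mixture of $H^\circ$ and $H$. For the functions $X$ used below, Taylor's formula gives, up to a negligible error,
\begin{equation}\label{lind}
\Big|\frac d{du}\E X(H^u)\Big|\le C\,\E\Big[N^{-2}\sum_{a<b}\sup|\nabla_{(a,b)}^4X|+N^{-1}\sum_a\sup|\nabla_{(a,a)}^2X|\Big].
\end{equation}
Each supremum is over the values $O(N^{-\eps})$ of the entry concerned.

Fix a small $\delta>0$ and let $z=2+i\eta$. We prove $G_{ij}-m_{sc}\delta_{ij}\prec N^{2\delta-\eps}$, uniformly in $u$, by lowering $\eta$ from $1$ to $N^{-2/3}$ in steps of ratio at most $N^\delta$. At each step we know that $G_{ij}\prec N^\delta$. This is trivial for $\eta=1$, and afterwards it follows from the previous step and \eqref{det}.

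By the resolvent identity, changing the entry $e=(a,b)$ changes $G_{ij}$ by $O_\prec(N^{2\delta-\eps})$. Also $\sup|\nabla_e^lG_{ij}|\prec N^{l\delta}(|G_{ia}|+|G_{ib}|)$ for $l\ge1$. Since $\sum_a|G_{ia}|^2=\Im G_{ii}/\eta$, the average of $|G_{ia}|$ over $a$ is $O_\prec(N^{\delta-1/6})$. Take
\[
X=|G_{ij}-m_{sc}\delta_{ij}|^{2p},\qquad Z=|G_{ij}-m_{sc}\delta_{ij}|+N^{2\delta-\eps}.
\]
As $Z\ge N^{-\eps}$, the bracket in \eqref{lind} is $O_\prec(N^{C\delta+4\eps-1/6}Z^{2p})$ with an absolute constant $C$. The exponent is negative for small $\delta$. Gronwall's inequality and \eqref{iso} give $\E X\le C_pN^{2p(2\delta-\eps)}$ for every $p$, which completes the step. Since $\delta$ is arbitrary, the first bound follows.

Now let $z=z_0$. We may assume that all $|G_{ij}|\le2$. The derivatives of the vector $Ge_i$ in the entry $(a,b)$, and its increment when this entry is changed, are bounded linear combinations of $Ge_a$ and $Ge_b$. Recall that $\Im G_{ii}=\Im z\,\|Ge_i\|^2$. For $X=(\Im G_{ii})^p$, each supremum in \eqref{lind} is therefore at most $C_p\sum_{c\in\{i,a,b\}}(\Im G_{cc})^p$. Gronwall's inequality for $\max_i\E(\Im G_{ii})^p$ gives the second bound. The last assertion is contained in the estimates of the increments.
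\end{proof}

By a diagonal argument we can fix $L=N^{o(1)}$, $L\ge\log N$, such that the following holds outside an event of negligible probability. First, $|\theta_j(W)|\le L/2$ for $j\le k+1$. Second, for each truncated matrix under consideration,
\begin{equation}\label{good}
\max_{i,j}|\cE_{ij}(z_0)|\le LN^{-\eps},\qquad \max_i\Im G_{ii}(z_0)\le LN^{-1/3}.
\end{equation}
The last inequality implies that
\begin{equation}\label{count}
\sum_j(1+\theta_j^2)^{-1}\le L,
\end{equation}
and that the eigenvectors with $|\theta_j|\le3L$ have coordinates $O_\prec(N^{-1/2})$. By \eqref{det}, simultaneously for all $|z-2|\le3LN^{-2/3}$,
\begin{equation}\label{near}
\cE_{ij}(z)\prec N^{-\eps}+\frac1{N\dist(z,\spec H)}.
\end{equation}
For light $H$ the same holds for $\langle x,\cE(z)y\rangle$, with $N^{-1/3}$ in place of $N^{-\eps}$. Deleting $O(\log^2N)$ rows and columns leaves a truncated matrix multiplied by $1+O(N^{-1}\log^2N)$. So these bounds also apply to such minors.

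\begin{definition}\label{def:stat}
Write $\Tr f$ for $\sum_jf(\theta_j)$. A \emph{statistic of scale} $\sigma\le1$ is a function $\Psi=g(\Tr f_1,\dots,\Tr f_m)$ with the following properties. The function $g$ and all its derivatives are bounded. Each $f_a$ vanishes to the left of some interval of length $O(\sigma)$ in $[-2L,2L]$, is constant to the right of it, and satisfies $f_a^{(l)}=O(\sigma^{-l})$ for all $l$. We put $\psi=N^{-1/3}/\sigma$.
\end{definition}

Let $\partial_{ij}$ be the derivative in the direction $e_ie_j^*$, defined by complex linearity from the hermitian directions. An operator is \emph{admissible} if it is a sum of boundedly many terms
\begin{equation}\label{adm}
w_p\sum_{i\ne j}c_{ij}\,\partial_{ij}^{p'}\partial_{ji}^{p-p'}\quad(p\ge3),\qquad
w_p\sum_ic_i\,\partial_{ii}^p\quad(p\ge2),
\end{equation}
with bounded $p$ and bounded deterministic coefficients.

\begin{lemma}\label{lem:power}
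Let $H$ be truncated, let $\Psi$ have scale $\sigma\ge N^{-1/3-\eps/2}$, and let $\cK_1,\dots,\cK_r$ be admissible.

{\rm a)} Every derivative of $\Psi$ of order $l$ is $O_\prec((1+\psi)^l)$, also after one entry is changed by $O(N^{-\eps})$. Hence $\cK_1\cdots\cK_r\Psi\prec(N^{1/2}(1+\psi)^3)^r$.

{\rm b)} Let $\sigma\ge N^{-1/9}$. Assume that $H$ is light, or that no $\cK_a$ has an off-diagonal term with $p=3$. Then $\cK_1\cdots\cK_r\Psi\prec N^{-\eps r/2}$.
\end{lemma}

\begin{proof}
Put $\eta=\sigma N^{-2/3}$ and apply the Helffer--Sj\"ostrand formula to the derivative of $\lambda\mapsto f(N^{2/3}(\lambda-2))$. This gives a complex measure $\mathfrak m$ on $\{|z-2|\le3LN^{-2/3},\ |\Im z|\le\eta\}$ such that
\begin{equation}\label{HS}
\partial_{ij}\Tr f=\int G_{ji}(z)\,d\mathfrak m,\qquad \int d\mathfrak m=0,\qquad
\int\Big(\frac\eta{|\Im z|}\Big)^l\,d|\mathfrak m|\le C
\end{equation}
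for $l$ up to any prescribed order. A derivative of $\Tr f$ of order $l$ is thus a sum of integrals of cyclic products of $l$ resolvent entries. By \eqref{near}, $G_{ij}\prec(1+\psi)\eta/|\Im z|$. This proves a).

For b) we may take each $\cK_a$ to be a single term \eqref{adm}, with its own summation indices. Each derivative $\partial_{ij}$ supplies one occurrence of $i$ and one of $j$ to the resolvent entries. Substitute $G_{ij}=-\delta_{ij}+\cE_{ij}$ and expand. Since $\int d\mathfrak m=0$, every cyclic product that survives contains a factor $\cE$.

After integration, each factor $\cE$ contributes $N^{-\eps}$, or $N^{-2/9}$ if $H$ is light. We assign the square root of this gain to each of its two indices. Call a summation index \emph{tied} if a Kronecker delta joins it to a different summation index. A group of $n\ge2$ indices tied together loses $n-1\ge n/2$ free summations. So each tied index gains $N^{-1/2}$. It remains to check that every $\cK_a$ receives a factor at most $N^{-\eps/2}$.

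Before any gain, $\cK_a$ has size $N^2w_p$ if it is off-diagonal and $Nw_p$ if it is diagonal. This is at most $N^{-\eps}$ except in the following cases.

If $\cK_a$ is off-diagonal with $p=4$, or diagonal with $p=2$, its size is $1$. One of its indices is tied or occurs in a factor $\cE$, since otherwise its derivatives would form cyclic products without $\cE$. The gain is at least $N^{-\eps/2}$.

If $\cK_a$ is off-diagonal with $p=3$, its size is $N^{1/2}$ and $H$ is light. An untied index of $\cK_a$ occurs in factors $\cE$ once or three times. If each of the two indices is tied or occurs three times, the total is at most $N^{1/2-2/3}$. Otherwise choose an untied index, say $i$, that occurs once, and sum over it first:
\[
\sum_ic_{ij}\cE_{il}=\langle v_j,\cE e_l\rangle,\qquad \|v_j\|\le CN^{1/2}.
\]
By the isotropic form of \eqref{near} this sum costs $N^{1/2}$ instead of $N$, so the total is at most $N^{-1/9}$. These sums can be performed for all such $\cK_a$ at once, because $v_j$ is deterministic and depends only on the index that was not chosen.
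\end{proof}

For an integer $p_0$, let $\cK_H$ be the formal series $\sum_e\log\E\exp(h_e\cdot\nabla_e)$, cut off after order $p_0$. Its coefficients are the cumulants of the entries. The difference of two such operators is admissible.

\begin{theorem}\label{thm:smooth}
Let $H$ be truncated and let $\Psi$ have scale $\sigma$. If $R$ and then $p_0$ are chosen large enough in terms of $\Gamma$ and $\eps$, then
\[
\E\Psi(H^1)=\sum_{r<R}\frac1{r!}\,\E\,(\cK_{H^1}-\cK_{H^0})^r\Psi(H^0)+O(N^{-\Gamma})
\]
in each of the following cases:

{\rm a)} $H^0=W$, $H^1=H$ and $\sigma\ge N^{-1/9}$;

{\rm b)} $H^0=H$, $H^1=H_\tau$, $N^{-1/3-\eps/2}\le\sigma\le N^{-1/9}$ and $1-\tau\le\sigma^2N^{-11/36}$.
\end{theorem}

\begin{proof}
Let $H^u$ be any mixture and put $\cK^u=\cK_{H^u}$. Let $\Psi'$ be the result of applying fewer than $R$ admissible operators to $\Psi$. We claim that
\[
\frac d{du}\E\Psi'(H^u)=\E\,\dot\cK^u\Psi'(H^u)+O(N^{-\Gamma}).
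\]
The left side is $\sum_e\E\int\Psi'\,d(\nu_e^1-\nu_e^0)$. Expand the $e$th term on each side in the entry $e$ about $0$. The formal series $\hat\nu=\int\exp(y\cdot\nabla_e)\,d\nu(y)$ satisfy $\hat\nu_e^1-\hat\nu_e^0=\hat\nu_e^u\,\partial_u\log\hat\nu_e^u$. Hence the terms with derivatives of order at most $p_0$ agree. By Lemma \ref{lem:power}a), the remainders add up to $O_\prec(N^{2+R}(N^{-\eps}(1+\psi))^{p_0+1})$. Since $\psi\le N^{\eps/2}$, the claim follows.

Let $\cK^*$ be the operator of the final matrix, $H$ in case a) and $H_\tau$ in case b). Operators with constant coefficients commute, so the following derivative telescopes:
\[
\frac d{du}\sum_{r<R}\frac{\E(\cK^*-\cK^u)^r\Psi(H^u)}{r!}
=\frac{\E\,\dot\cK^u(\cK^*-\cK^u)^{R-1}\Psi(H^u)}{(R-1)!}+O(N^{-\Gamma}).
\]

In case a) we pass by mixtures from $W$ to $H^\circ$ and then from $H^\circ$ to $H$. On the first part the matrices are light. On the second the off-diagonal third cumulants are constant. So Lemma \ref{lem:power}b) bounds the first term on the right by $O_\prec(N^{-\eps R/2})$.

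In case b) put $t=\sigma^2N^{-11/36}$. The part of order $p$ of $\cK_{H_\tau}-\cK_H$ is $\tau^p-1$ times that of $\cK_H-\cK_W$. Thus the moments of order $p$ differ by $O(tw_p)$, and $\dot\cK^u/t$ and $(\cK^*-\cK^u)/t$ are admissible. Since $tN^{1/2}(1+\psi)^3\le CN^{-1/36}$, Lemma \ref{lem:power}a) finishes the proof.
\end{proof}

We now introduce the smoothed indicators. Fix a smooth nondecreasing $f$ with $f=0$ on $(-\infty,0]$ and $f=1$ on $[1,\infty)$. Put
\[
f_{i,\sigma}(x)=f\Big(\frac{x-s_i}\sigma-(k-i)\Big),\qquad
\Phi_\sigma=\prod_{i=1}^k\big[1-f(\Tr f_{i,\sigma}-i+1)\big].
\]
The function $f_{i,\sigma}$ varies only on the \emph{window} $s_i+[(k-i)\sigma,(k-i+1)\sigma]$. The windows have disjoint interiors, and their order does not depend on $\sigma$. Let $\Phi_0$ be the indicator of $\{\theta_i\le s_i,\ i\le k\}$. Writing $s+u$ for $(s_1+u,\dots,s_k+u)$, we have
\begin{equation}\label{sandwich}
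\Phi_\sigma(s-k\sigma)\le\Phi_0(s)\le\Phi_\sigma(s).
\end{equation}

Given $\bar\sigma$ and $M$, interpolate $\sigma\mapsto\Phi_\sigma$ at $M$ equally spaced points of $[\bar\sigma/4,\bar\sigma]$ by a polynomial of degree less than $M$. Let $\bar\Phi$ be its value at $\sigma=0$. This is a statistic of scale $\bar\sigma$.

A \emph{weight} is a polynomial of bounded degree in finitely many power sums $\sum_j\theta_j^p$, with coefficients bounded by a fixed power of $N$. Let $W^-$ be $W$ with its first row and column deleted.

\begin{theorem}\label{thm:sharp}
For all sufficiently large $M$ the following holds uniformly in $s\in[-L,L]^k$.

{\rm a)} If $H$ is truncated and $\bar\sigma=N^{-1/9}$, then $\E\Phi_0(H)=\E\bar\Phi(H)+O(N^{-\Gamma})$.

{\rm b)} Fix a weight $P$ and $\delta>0$, and let $\bar\sigma=N^{-\delta}$. Then $\E[P\Phi_0]=\E[P\bar\Phi]+O(N^{-\Gamma})$ for $W$ and for $W^-$.
\end{theorem}

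The proof occupies the next two sections, in which we allow $|s_i|\le L+1$.

\section{Matrices with a Gaussian Component}

We begin with two deterministic lemmas. For integers $\mathbf n=(n_1,\dots,n_k)$ and $x\in\mathbb R^n$, let $\Phi_\sigma^{\mathbf n}(x)$ be $\Phi_\sigma$ with $\Tr f_{i,\sigma}$ replaced by $n_i+\sum_{j\le n}f_{i,\sigma}(x_j)$. This is the form that $\Phi_\sigma$ takes when all but $n$ eigenvalues are fixed outside the windows.

\begin{lemma}\label{lem:sigma}
Let $J$ be a union of at most $k$ disjoint compact intervals that contains the windows for all $\sigma\le\bar\sigma$. Let $\mathcal C=\{x\in J^n:x_1\ge\dots\ge x_n\}$, and let $\varrho$ be smooth on each component of $\mathcal C$. Then on $[0,\bar\sigma]$ the function $\sigma\mapsto\int_{\mathcal C}\Phi^{\mathbf n}_\sigma\varrho$ differs from a polynomial of degree less than $M$ by at most
\[
C_{n,M}(1+|J|)^n\,\bar\sigma^M\,\|\varrho\|_{C^M}.
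\]
\end{lemma}

\begin{proof}
The endpoints of the windows cut $J$ into intervals whose endpoints are affine in $\sigma$, with slopes at most $k$. Split $\mathcal C$ according to the interval containing each $x_j$, and map each interval affinely onto $[0,1]$. In the new variables neither the domain nor $\Phi_\sigma^{\mathbf n}$ depends on $\sigma$. The Jacobian is a product of $n$ affine functions of $\sigma$, and the argument of $\varrho$ is affine in $\sigma$. Now apply Taylor's formula at $\sigma=0$.
\end{proof}

\begin{lemma}\label{lem:markov}
Let $\varphi=\Pi e^V$, where $\Pi$ is a polynomial of degree at most $d\ge1$, and $V$ is real with $|V^{(l)}|\le C_lr^{-l}$ on $[x-r,x+r]$ for all $l\ge2$. Then for all $l\ge0$,
\[
|\varphi^{(l)}(x)|\le C'_l\,(d^2/r)^{l+1}\int_{x-r}^{x+r}|\varphi| .
\]
\end{lemma}

\begin{proof}
We may assume that $x=0$, $r=1$, $V(0)=0$ and $a=V'(0)\ge0$. Let $\|\cdot\|$ be the supremum norm on $[0,1]$. By Markov's inequality $\|\Pi'\|\le2d^2\|\Pi\|$. Hence $|\Pi|\ge\|\Pi\|/2$ on a subinterval of $[0,1]$ of length $1/(4d^2)$. On its right half $V\ge a/(8d^2)-C$, so
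\[
\|\Pi\|\le Cd^2e^{-a/(8d^2)}\int_0^1|\varphi|.
\]
Markov's inequality also gives $|\varphi^{(l)}(0)|\le C(d^2+a)^l\|\Pi\|$. Finally, $(d^2+a)^le^{-a/(8d^2)}\le Cd^{2l}$.
\end{proof}

The point of Lemma \ref{lem:markov} is that it needs no bound on $V'$.

\begin{lemma}\label{lem:gauss}
Let $H$ be truncated and put $\rho^2=\frac2\beta(1-\tau^2)N^{1/3}$. Assume that $\rho\ge N^{-1}$ and $\bar\sigma\le N^{-\delta}\min(\rho,1)$, with $\delta>0$ fixed.

{\rm a)} There is $K=K(\delta,\Gamma)$ such that a given set $J\subset[-2L,2L]$ of measure $O(\bar\sigma)$ contains $K$ or more of the $\theta_j(H_\tau)$ with probability $O(N^{-\Gamma})$.

{\rm b)} Let $P$ be a weight. For large $M$, the function $\sigma\mapsto\E[P\Phi_\sigma](H_\tau)$ is within $O(N^{-\Gamma})$ of a polynomial of degree less than $M$ on $[0,\bar\sigma]$.

The same holds for $W^-$ in place of $H_0=W$.
\end{lemma}

\begin{proof}
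In this proof the eigenvalues are labelled in random order, and $\Delta$ is the Vandermonde determinant. Given $H$, the matrix $H_\tau$ has a density proportional to $\exp\big(-\beta N\Tr(H_\tau-\tau H)^2/(4(1-\tau^2))\big)$. Condition also on the eigenvectors of $H_\tau$. By Weyl's integration formula, $\theta$ then has a density on all of $\mathbb R^N$ proportional to
\[
|\Delta(\theta)|^\beta\prod_je^{-(\theta_j-a_j)^2/(2\rho^2)},
\]
for some numbers $a_j$. Fix $n$ and condition further on the $\theta_l$ with $l>n$. The density of $x=(\theta_1,\dots,\theta_n)$ is $|\varphi|$, where
\[
\varphi(x)=Z^{-1}\Delta(x)^\beta\prod_{j\le n}\Big(e^{-(x_j-a_j)^2/(2\rho^2)}\prod_{l>n}(x_j-\theta_l)^\beta\Big).
\]

Let $\Omega_n$ be the event $\sum_{l>n}(1+\theta_l^2)^{-1}\le L$, which is implied by \eqref{count}. On $\Omega_n$ there are $O(L^3)$ indices $l$ with $|\theta_l|\le3L$. In each variable $x_j$, put their factors into $\Pi$, together with $\Delta^\beta$ and $P$. Put the remaining factors into $e^V$. Then Lemma \ref{lem:markov} applies with $d=O(L^3)$ and $r=\min(\rho,1/L)$. Differentiating in the other variables preserves this form, so we can apply the lemma to one variable after another. On $[-2L,2L]^n$ we obtain
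\begin{equation}\label{dens}
|\nabla^l(P\varphi)|\le C\,(L^6/r)^{l+n}\int_{[-3L,3L]^n}|P\varphi| .
\end{equation}

Take $P=1$ and $l=0$. Up to a negligible error, the probability that $J$ contains at least $n$ eigenvalues is at most
\[
C\Big(\frac{|J|L^6}r\Big)^n\binom Nn\Prob\big(\Omega_n;\ |\theta_1|,\dots,|\theta_n|\le3L\big)
\le C\Big(\frac{|J|L^9}r\Big)^n .
\]
Here we used exchangeability: the last two factors on the left give the expected number of certain $n$-element subsets of a set of $O(L^3)$ eigenvalues. This proves a).

For b), let $J$ be the closed $k\bar\sigma$-neighborhood of $\{s_1,\dots,s_k\}$. By a) and the Cauchy--Schwarz inequality, for a large constant $K$,
\[
\E[P\Phi_\sigma]=\sum_{n<K}\frac{N!}{(N-n)!}\,
\E\Big[\mathbf 1_{\Omega_n}\mathbf 1_{\{\theta_l\notin J,\ l>n\}}\int_{\mathcal C}\Phi^{\mathbf n}_\sigma\,P\,|\varphi|\Big]+O(N^{-\Gamma}).
\]
The vector $\mathbf n$ is determined by the $\theta_l$ with $l>n$. On each component of $\mathcal C$ the sign of $\varphi$ is constant. By Lemma \ref{lem:sigma} and \eqref{dens}, the sum differs from a polynomial by $O(N^C(\bar\sigma L^6/r)^M)$, where $C$ does not depend on $M$. This proves b). The eigenvalue density of $W^-$ has the same form, so the proof applies to it as well.
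\end{proof}

\begin{corollary}\label{cor:wegner}
Let $H$ be truncated. There is $K=K(\eps,\Gamma)$ such that a given interval of length $O(N^{-\eps/3})$ in $[-3L/2,3L/2]$ contains $K$ or more of the $\theta_j$ with probability $O(N^{-\Gamma})$.
\end{corollary}

\begin{proof}
Let $f_1\ge0$ be a bump function of scale $N^{-\eps/3}$ that equals $1$ on the interval. Let $g\ge0$ vanish below $K-1$ and equal $1$ above $K$. Apply Theorem \ref{thm:smooth}a) to $\Psi=g(\Tr f_1)$. Each term $(\cK_H-\cK_W)^r\Psi(W)$ is $O_\prec(1)$ by Lemma \ref{lem:power}b). It vanishes unless $W$ has at least $K-1$ rescaled eigenvalues in the support of $f_1$. Now use Lemma \ref{lem:gauss}a) with $\tau=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

Theorem \ref{thm:smooth}b) and Lemma \ref{lem:gauss} will handle the scales above $N^{-1/3-\eps/2}$. The following lemma handles the finer scales, including those on which a single discrete entry is visible.

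\begin{lemma}\label{lem:fine}
Let $H$ be truncated. For large $M$, the function $\sigma\mapsto\E\Phi_\sigma(H)$ is within $O(N^{-\Gamma})$ of a polynomial of degree less than $M$ on $[N^{-\Gamma},N^{-1/3-\eps/2}]$.
\end{lemma}

We first represent the relevant eigenvalues by a matrix of bounded size. Put $p_*=\lceil4\Gamma\rceil$ and $m=\lceil\log^2N\rceil$, and split off the first $mp_*$ rows and columns:
\[
H=\begin{pmatrix}A&B^*\\B&H'\end{pmatrix}.
\]
Primes refer to $H'$. By Corollary \ref{cor:wegner} there is a constant $K$ such that the following holds with probability $1-O(N^{-\Gamma})$: the matrix $H'$ satisfies \eqref{good}, and fewer than $K$ of its rescaled eigenvalues lie within $N^{-\eps/3}$ of $\{s_1,\dots,s_k\}$. We fix such an $H'$. Until the end of the proof of Lemma \ref{lem:fine}, all probabilities are conditional on it.

Let $J$ be the $aN^{-\eps/2}$-neighborhood of $\{s_1,\dots,s_k\}$. By the pigeonhole principle we can choose $a\in\{2,4,\dots,2K\}$ so that every $\theta_j(H')$ is at distance at least $N^{-\eps/2}$ from $\partial J$. Put $g=N^{-2/3-\eps/2}$, and let $\gamma$ be the boundary of $2+N^{-2/3}J+i[-g,g]$. This contour has length $O(g)$ and is at distance at least $g$ from $\spec H'$.

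Let $\Lambda$ be the diagonal matrix of the $n<K$ eigenvalues of $H'$ inside $\gamma$. Let the columns of $U$ be their eigenvectors, extended by zeros when necessary. The entries of $U$ are $O_\prec(N^{-1/2})$, and those of $\cE'(z)$ are $O_\prec(N^{-\eps})$ on $\gamma$.

Suppose that the pairs $(X_l,X_l')$ are independent and centered, and that $\sum_l\E(|X_l|^q+|X_l'|^q)\le C_q$ for all $q\ge2$. Then for deterministic coefficients,
\begin{equation}\label{lde}
\sum_la_lX_l\prec\max|a_l|,\qquad \sum_{l,l'}a_{ll'}\overline{X_l}X'_{l'}\prec\max|a_{ll'}| .
\end{equation}
Indeed, in the expansion of a high moment each index must occur at least twice, and then its summation contributes $O(1)$. We apply \eqref{lde} to the columns of $B$, and to the centered products $N^{2\eps}(\overline{B_{lj}}B_{lj'}-\E\overline{B_{lj}}B_{lj'})$. This gives $\|B^*B-1\|\prec N^{-2\eps}$. Also $\|A\|\prec N^{-\eps}$. Using a net on $\gamma$, we get
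\begin{equation}\label{blocks}
\begin{gathered}
\|A\|+\|B^*B-1\|=o(1),\qquad \|U^*B\|+\|B^*U\|\prec N^{-1/2},\\
\sup_{z\in\gamma}\|B^*\cE'(z)B\|\prec N^{-\eps}.
\end{gathered}
\end{equation}

At the real points $z$ of $\gamma$, the Schur complement $A-z-B^*G'B=-1+o(1)$ is negative definite. So $H$ and $H'$ have equally many eigenvalues to the right of each such point. The Schur complement formula also gives
\[
U^*G(z)U=(\Lambda-z)^{-1}-(\Lambda-z)^{-1}T(z)(\Lambda-z)^{-1},
\]
where $T(z)=U^*B(z-A+B^*G'B)^{-1}B^*U$. On $\gamma$, \eqref{blocks} implies
\[
T(z)=T_0+O_\prec(N^{-1-\eps}),\qquad T_0=U^*B(2-A-B^*B)^{-1}B^*U .
\]
Let $S_j=-\frac1{2\pi i}\oint_\gamma(z-2)^jU^*G(z)U\,dz$. Evaluating the term with $T_0$ by residues, we find
\[
S_0=1+O_\prec(N^{-1/3-\eps/2}),\qquad S_1=\Lambda-2+T_0+O_\prec(N^{-1-\eps/2}).
\]
Since $\|S_1\|\prec N^{-2/3}$, it follows that
\begin{equation}\label{X}
X:=S_0^{-1/2}S_1S_0^{-1/2}=\Lambda-2+T_0+O_\prec(N^{-1-\eps/2}).
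\end{equation}
We put $X=0$ where this formula is undefined.

If $\mathsf P$ is the spectral projection of $H$ for the interior of $\gamma$, the columns of $\mathsf PUS_0^{-1/2}$ form an orthonormal basis of its range. Hence the eigenvalues of $N^{2/3}X$ are exactly the $\theta_j(H)$ that lie in $J$. The derivation of \eqref{X} used only \eqref{blocks}. It remains valid when $A$, $B$ and $B^*$ are continued analytically as independent matrices.

The next lemma replaces Cram\'er's condition. We write $|\Theta|$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:cf}
The expectation $\E\exp(i\Tr\Theta X)$ is negligible, uniformly over $n\times n$ matrices $\Theta$ of the symmetry class of $H$ with $N^{1+\eps/4}\le|\Theta|\le N^{2\Gamma+1}$.
\end{lemma}

\begin{proof}
{\it Choice of the variables.} Choose integers $1\le p\le p_*$ and $N^{1/5}\le n_*\le N^{1-\eps/5}$ such that
\[
\varkappa:=|\Theta|\,n_*\,N^{-(p+3)/2}\asymp N^{\eps/100}.
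\]
This is possible because the ranges of $|\Theta|$ for consecutive values of $p$ overlap. For a set $I$ of row indices of $H'$, let $U_I$ be the corresponding rows of $U$. Choose disjoint sets $I,I'$ of size $n_*$ such that $U_I^*U_I$ and $U_{I'}^*U_{I'}$ are at least $n_*/(2N)$. Random sets have this property by Chebyshev's inequality, since the entries of $U_I^*U_I$ then have variance $O_\prec(n_*N^{-2})$.

Call an off-diagonal entry $h$ of $A$, or an entry $h$ of $B$, \emph{small} if $|h|\le K_0N^{-1/2}$. Put $h^\flat=(h-\E[h\,|\,\text{small}])\mathbf 1_{\text{small}}$. Let $\mathcal G$ record which entries are small, and the values of all other entries. Given $\mathcal G$, the $h^\flat$ are independent, centered and $O(N^{-1/2})$. By the fourth moment bound we can fix $K_0$ so that each entry is small with probability at least $3/4$, and so that a small entry has conditional covariance at least $1/(2\beta N)$.

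Label the first $mp_*$ indices by pairs $(r,a)$, with $r\le m$ and $a\le p_*$. We use $p+1$ groups of variables, in each of which $r$ runs from $1$ to $m$:
\begin{gather*}
Z_0=\big(B^\flat_{l,(r,1)}\big)_{l\in I},\qquad Z_p=\big(B^\flat_{l,(r,p)}\big)_{l\in I'},\\
Z_a=\big(A^\flat_{(r,a),(r,a+1)}\big)\qquad(0<a<p).
\end{gather*}
They form $m$ disjoint chains leading from $I$ to $I'$.

{\it Decoupling.} For $a<p$ let $Z_a'$ be a conditionally independent copy of $Z_a$ given $\mathcal G$, and put $Y_a=Z_a'-Z_a$. Put $Y_p=Z_p$. We regard $Y_0,Y_p$ as increments of $B$, and the other $Y_a$ as hermitian increments of $A$. Then $\|Y_a\|\prec y_a$, where
\[
y_0=y_p=\sqrt{n_*/N}\le N^{-\eps/10},\qquad y_a=N^{-1/2}\quad(0<a<p).
\]
Note that $\varkappa=|\Theta|N^{-1}\prod_ay_a$.

Let $X(\zeta)$ be the value of $X$ after $Z_p$ is set to $0$ and $\sum_a\zeta_aY_a$ is added. Put
\[
\phi(Z_p)=\sum_{\omega\in\{0,1\}^p}(-1)^{p-|\omega|}\Tr\Theta X(\omega,1).
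\]
Apply the Cauchy--Schwarz inequality in $Z_0,\dots,Z_{p-1}$ in turn, given $\mathcal G$, and then Jensen's inequality. This gives
\begin{equation}\label{decouple}
|\E e^{i\Tr\Theta X}|^{2^p}\le\E e^{i\phi(Z_p)}.
\end{equation}
Moreover,
\[
\phi(Z_p)-\phi(0)=\int_{[0,1]^{p+1}}\Tr\Theta\,\partial_{\zeta_0}\cdots\partial_{\zeta_p}X\,d\zeta .
\]

{\it The mixed derivative.} The bounds \eqref{lde} also apply to the columns of $Y_0/y_0$ and $Y_p/y_p$. So, for any small $\delta>0$, \eqref{blocks} and \eqref{X} hold on the complex polydisc $|\zeta_a|\le N^{-\delta}/y_a$. By Cauchy's estimate, the error term in \eqref{X} contributes $O_\prec(N^{-1-\eps/2}\prod y_a)$ to the mixed derivative on $[0,1]^{p+1}$.

Next we differentiate $T_0$ on this cube. There the rows of $B$ in $I\cup I'$ have norm $O_\prec(N^{-\eps/10})$, and $(2-A-B^*B)^{-1}=1+O_\prec(N^{-\eps/10})$. Also $Y_0^*Y_p=0$. Hence every term in which a derivative falls on the inner factor $B^*B$ is $O_\prec(N^{-1-\eps/10}\prod y_a)$. In the other terms we may replace the inverse by $1$, with the same error. The matrices $Y_1,\dots,Y_{p-1}$ must then connect the labels $(r,1)$ and $(r,p)$, which forces their order. Thus
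\[
\partial_{\zeta_0}\cdots\partial_{\zeta_p}X
=U^*Y_0Y_1\cdots Y_{p-1}Y_p^*U+\text{adjoint}+O_\prec\Big(N^{-1-\eps/10}\prod y_a\Big).
\]
Consequently
\begin{equation}\label{linear}
\begin{gathered}
\phi(Z_p)=\phi(0)+\phi_1(Z_p)+O_\prec(N^{-\eps/20}),\\
\phi_1=\sum_{r\le m}\sum_{l\in I'}2\Re\Big(c_{rl}\sqrt N\,\overline{B^\flat_{l,(r,p)}}\Big),\qquad
c_{rl}=N^{-1/2}a_r(U\Theta U^*\mathbf y_r)_l .
\end{gathered}
\end{equation}
Here $\mathbf y_r$ is the column $(r,1)$ of $Y_0$, and $a_r$ is the product of the entries of $Y_1,\dots,Y_{p-1}$ along the $r$th chain.

{\it The linear part.} By \eqref{lde}, $c_{rl}\prec\varkappa/\sqrt{n_*}\le N^{-1/11}$. For a lower bound, note that $\mathbf y_r$ has independent centered coordinates on $I$, of size $O(N^{-1/2})$ and of variance at least $c/N$. By the choice of $I$ and the Paley--Zygmund inequality, with probability at least $c$,
\[
\|\Theta U^*\mathbf y_r\|^2\ge c\,n_*N^{-2}|\Theta|^2
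\quad\text{and}\quad |a_r|^2\ge cN^{-(p-1)}.
\]
By the choice of $I'$ we then have $\sum_{l\in I'}|c_{rl}|^2\ge c\varkappa^2$. With conditional probability at least $1/2$, at least half of this sum comes from indices $l$ for which $B_{l,(r,p)}$ is small. These events are independent for different $r$, and $m\ge\log^2N$. So, outside an event of negligible probability, they occur for some $r$.

When they do, the conditional expectation of $e^{i\phi_1}$ over $Z_p$ factorizes, and each small entry contributes a factor of modulus at most $\exp(-c|c_{rl}|^2)$. A monomial of bounded degree affects only boundedly many factors. For every such monomial $\mathsf m$ we get
\begin{equation}\label{mono}
|\E_{Z_p}\,\mathsf m(Z_p)\,e^{i\phi_1}|\le C\exp(-c\varkappa^2).
\end{equation}

{\it The nonlinear part.} Fix any $\Gamma'$. The function $\zeta_p\mapsto\phi(\zeta_pZ_p)$ is analytic and $O(N^{2\Gamma+1})$ for $|\zeta_p|\le N^{\eps/20}$. So $\phi(Z_p)$ equals its Taylor polynomial at $Z_p=0$, of some bounded degree, up to $O(N^{-\Gamma'})$. The coefficients of this polynomial are bounded by a power of $N$. Indeed, at $Z_p=0$ the bounds \eqref{blocks} survive arbitrary complex changes of size $N^{-3}$ in the entries, and Cauchy's estimate applies.

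Thus the error in \eqref{linear} is, up to $O(N^{-\Gamma'})$, a polynomial in $Z_p$ whose value is $O_\prec(N^{-\eps/20})$. Expanding its exponential to a sufficiently high order, we obtain
\[
\E e^{i\phi(Z_p)}=\E\big[e^{i\phi(0)+i\phi_1}\,\Pi(Z_p)\big]+O(N^{-\Gamma'}).
\]
Here $\Pi$ has bounded degree, and its coefficients are bounded by a power of $N$ and do not depend on $Z_p$. We set $\Pi=0$ on the exceptional events that do not involve $Z_p$. By \eqref{mono} the last expectation is negligible. Since $\Gamma'$ is arbitrary, \eqref{decouple} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fine}]
Let $\hat X=N^{2/3}X$. Outside an event of negligible probability, $\Phi_\sigma(H)$ is $\Phi_\sigma^{\mathbf n}$ evaluated at the eigenvalues of $\hat X$, where $\mathbf n$ depends only on $H'$. If $n=0$, this does not depend on $\sigma$. So assume $n\ge1$.

On the space of $n\times n$ matrices of our symmetry class, let $\chi$ be a smooth radial cutoff that equals $1$ for $|\hat X|\le2L\sqrt n$ and $0$ for $|\hat X|\ge3L\sqrt n$. Put $u=\chi\Phi_\sigma^{\mathbf n}$. Let $\varphi_r$ be a Schwartz approximate identity of scale $r$ whose Fourier transform is $1$ on the ball of radius $1/r$ and $0$ outside the ball of radius $2/r$. Take $r=N^{-1/3-\eps/4}$ and $r'=N^{-2\Gamma}$.

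The Lipschitz constant of $u$ is $O(N^\Gamma)$, so $u-u*\varphi_{r'}=O(N^{-\Gamma})$. By Fourier inversion and Lemma \ref{lem:cf}, $\E\,u*(\varphi_{r'}-\varphi_r)(\hat X)$ is negligible. Therefore
\[
\E\Phi_\sigma(H)=\int\Phi^{\mathbf n}_\sigma(Y)\,\chi(Y)\,\E\varphi_r(\hat X-Y)\,dY+O(N^{-\Gamma}).
\]
Weyl's integration formula puts this integral into the form of Lemma \ref{lem:sigma}, with $J$ replaced by $[-3L\sqrt n,3L\sqrt n]$. The function $\varrho$ is $\Delta^\beta$ times a smooth function, and $\|\varrho\|_{C^M}=O(N^Cr^{-M})$ with $C$ independent of $M$. So the distance to a polynomial is $O(N^{C-M\eps/4})$. It remains to take $M$ large and to average over $H'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Part b) is immediate from Lemma \ref{lem:gauss}b). For part a), let $u(\sigma)=\E\Phi_\sigma(H)$, $\sigma_j=2^{-j}N^{-1/9}$ and $\sigma_*=N^{-\Gamma-2}$. We claim that for every $j$ with $\sigma_j\ge\sigma_*$ there is a polynomial $\Pi_j$ of degree less than $M$ such that
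\[
u=\Pi_j+O(N^{-\Gamma-3})\quad\text{on }[\sigma_j/4,\sigma_j].
\]

For $\sigma_j\le N^{-1/3-\eps/2}$ this is Lemma \ref{lem:fine}, with $\Gamma+3$ in place of $\Gamma$. For larger $\sigma_j$ put $t=\sigma_j^2N^{-11/36}$. By Theorem \ref{thm:smooth}b), $\E\Phi_\sigma(H_\tau)$ is a polynomial of bounded degree in $\tau\in[1-t,1]$, up to $O(N^{-\Gamma-3})$. By Lagrange interpolation, its value at $\tau=1$ is a fixed linear combination of its values at finitely many points of $[1-t,1-t/2]$, up to the same error. At these points $\rho\asymp\sigma_jN^{1/72}$, so Lemma \ref{lem:gauss}b) proves the claim.

The polynomials $\Pi_j$ and $\Pi_{j+1}$ differ by $O(N^{-\Gamma-3})$ on $[\sigma_j/4,\sigma_j/2]$. Their degrees are bounded, so the same holds on $[0,\sigma_j/2]$. There are $O(\log N)$ values of $j$, and $\Pi_0'=O(N^{1/9})$ on $[0,\sigma_0]$. Hence
\[
u(\sigma_*)=\Pi_0(0)+O(N^{-\Gamma})=\E\bar\Phi(H)+O(N^{-\Gamma}).
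\]
We apply this at $s$ and at $s-k\sigma_*$. Since $\bar\Phi$ is Lipschitz in $s$ with constant $O(N^2)$, \eqref{sandwich} completes the proof.
\end{proof}

\section{Expansions for the Gaussian Ensembles}

Put $\hbar=N^{-1/3}$, $c=2/\beta$ and $b=\beta N/2$. For functions $u_N$ of $s$ we write $u_N=\cO(a_N)$ if $\sup_s|\cD u_N|\prec a_N$ for every $\cD\in\cA$. We say that $u_N$ has a \emph{complete expansion} if there are $\mathcal B_j\in\cA$ such that $u_N=\sum_{j\le m}\hbar^j\mathcal B_jF+\cO(\hbar^{m+1})$ for every $m$. Once all $\cD F$ are known to be bounded, taking one more term removes the factor $N^{o(1)}$ from such a remainder.

For a function $\Psi$ of the spectrum and a deterministic matrix $Y$,
\begin{equation}\label{shift}
\E\Psi(W+Y)=e^{-b\Tr Y^2/2}\,\E\big[\Psi(W)e^{b\Tr WY}\big].
\end{equation}
This is analytic in $Y$ and invariant under conjugation. Average over the eigenvectors of $W$, using that Haar moments of fixed order are rational in $N$ \cite{CS}. Each Taylor coefficient at $Y=0$ becomes $\E[P\Psi]$, where $P$ is a weight that does not depend on $\Psi$ and whose coefficients are rational in $\hbar$.

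Let $\Xi(Y)=\E\Phi_0(W+Y)$. By invariance we can write, up to any fixed degree,
\begin{equation}\label{Xi}
\Xi(Y)=\sum_\pi A_\pi\,p_\pi(Q),\qquad Q=Y(1-Y)^{-1},\qquad p_\pi(Q)=\prod_a\Tr Q^{\pi_a}.
\end{equation}
The sum runs over integer partitions $\pi$. The $A_\pi$ are functions of $s$ and $N$, and $A_\emptyset=F_N$.

\begin{theorem}\label{thm:gauss}
For every $\cD\in\cA$ the function $\cD F$ exists and is bounded. Each $A_\pi$ has a complete expansion that starts at order $\hbar^{|\pi|}$. Moreover,
\begin{gather}
F_N(s)=\Big[\Big(1+\frac{\hbar^2}{20}\ell_2-\frac{3\hbar^2}{20\beta}\ell_0^2\Big)F\Big]\Big(s+\frac{c-1}2\hbar\Big)+\cO(\hbar^3),\label{FN}\\
A_{(1)}=-\hbar\ell_0F_N,\qquad A_{(1,1)}=\tfrac12\hbar^2\ell_0^2F_N+\cO(\hbar^3),\qquad A_{(2)}=\cO(\hbar^3).\label{Alow}
\end{gather}
\end{theorem}

We need three lemmas. Let $\varpi$ be the joint density of the $\theta_j(W)$. Put $v_p=\sum_j\theta_j^p\partial_{\theta_j}$ and $v_p^\dagger P=\varpi^{-1}\sum_j\partial_{\theta_j}(\theta_j^pP\varpi)$.

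\begin{lemma}\label{lem:vir}
If $P$ is a weight, so is $v_p^\dagger P$, and
\begin{equation}\label{ibp}
\ell_p\E[P\Phi_0]=\E[(v_p^\dagger P)\Phi_0].
\end{equation}
Each $A_\pi$ is a finite linear combination of functions $\cD F_N$, $\cD\in\cA$, with coefficients rational in $\hbar$.
\end{lemma}

\begin{proof}
Formula \eqref{ibp} is the divergence theorem on the region $\{\theta_1>\dots>\theta_N;\ \theta_i\le s_i,\ i\le k\}$. Explicitly,
\[
v_p^\dagger P=v_pP+P\Big(p\sum_j\theta_j^{p-1}+\beta\sum_{i<j}\frac{\theta_i^p-\theta_j^p}{\theta_i-\theta_j}
-\frac\beta\hbar\sum_j\theta_j^p-\frac{\beta\hbar}2\sum_j\theta_j^{p+1}\Big).
\]
The part of highest degree comes from $-\frac{\beta\hbar}2P\sum_j\theta_j^{p+1}$. By induction on the degree, every product of power sums is a combination of the functions $v_{p_1}^\dagger\cdots v_{p_m}^\dagger1$, with coefficients rational in $\hbar$. The last assertion now follows from \eqref{ibp}.
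\end{proof}

Let $\xi=\Xi(ye_1e_1^*)$, and expand it as $\sum_m\xi_mq^m$ in the variable $q=y/(1-y)$. Let $F_N^-=\E\Phi_0(W^-)$. The limit $y\to-\infty$, that is $q\to-1$, deletes the first row and column.

\begin{lemma}\label{lem:bounds}
We have $A_\pi=\cO(\hbar^{|\pi|})$. For every $m_0$,
\[
F_N^-=\sum_{m<m_0}(-1)^m\xi_m+\cO(\hbar^{m_0}).
\]
\end{lemma}

\begin{proof}
Fix $\cD=\ell_{p_1}\cdots\ell_{p_r}$. By \eqref{ibp} and its analogue for $W^-$, applying $\cD$ to any of the functions in the lemma gives a function $\E[P\Phi_0]$, with a weight $P$ that does not depend on $s$. Such a function changes negligibly when each $s_i$ is replaced by the nearest point of $[-L,L]$. So we may assume $s\in[-L,L]^k$.

Take $\bar\sigma=N^{-\delta}$. By \eqref{ibp}, Theorem \ref{thm:sharp}b) and integration by parts,
\begin{equation}\label{transfer}
\cD\,\E[P\Phi_0]=\E[P\Psi]+O(N^{-\Gamma}),\qquad \Psi=(-1)^rv_{p_r}\cdots v_{p_1}\bar\Phi,
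\end{equation}
for both $W$ and $W^-$. The function $\Psi$ is $(L/\bar\sigma)^C$ times a statistic of scale $\bar\sigma$, where $C$ depends only on $\cD$. The one difference from Definition \ref{def:stat} is that $g$ now grows polynomially. This is harmless, since its arguments are $O_\prec(1)$ for $W$ and for all the matrices $W+Y\le W$ below.

Let $Y=\operatorname{diag}(y_1,\dots,y_d,0,\dots,0)$, with $d$ fixed and $q_a=y_a/(1-y_a)\in(-1,0]$. In the next formula all matrices are restricted to the upper $d\times d$ corner, and $\cE$ refers to $W$. The resolvent $G^Y$ of $W+Y$ satisfies
\[
(1-Y)G^Y(1-Y)=\cE_Q-(1-Y),\qquad \cE_Q=\cE(1+Q\cE)^{-1}.
\]
By \eqref{HS},
\[
\partial_{q_a}\Tr f=\int(\cE_Q)_{aa}\,d\mathfrak m,\qquad \partial_{q_a}\cE_Q=-\cE_Qe_ae_a^*\cE_Q .
\]
By \eqref{iso}, $\cE_Q(z_0)\prec N^{-1/3}$ uniformly in $q$. Apply \eqref{det} to $W+Y$ and the vectors $(1-y_a)e_a$. This gives $\cE_Q(z)\prec1/(N|\Im z|)$ on the support of $\mathfrak m$. Hence each derivative of order $m$ of $\E\Psi(W+Y)$ in $q$ is $O_\prec(N^{(C+m)\delta}\hbar^m)$, uniformly on $(-1,0]^d$.

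The $p_\pi$ with $|\pi|=d$ are linearly independent in $d$ variables, and $\delta$ is arbitrary. So the bound at $q=0$ and \eqref{transfer} give the first assertion. For the second, take $d=1$ and use Taylor's formula on $(-1,0]$.
\end{proof}

\begin{lemma}\label{lem:rec}
There are $\mathcal S_j\in\cA$ such that, for every $m$,
\[
F_{N-1}-F_N=\sum_{4\le j\le m}\hbar^j\mathcal S_jF_N+\cO(\hbar^{m+1}).
\]
The first two are $\mathcal S_4=\frac{c-1}6\ell_0$ and $\mathcal S_5=\frac1{30}\ell_2-\frac c{20}\ell_0^2$.
\end{lemma}

\begin{proof}
We first derive an exact equation for $\xi$. Put $E_i=2+\hbar^2s_i$ and consider the formal series
\[
\chi(z)=\E\Big[\Phi_0\prod_j(z-\lambda_j)^{-\beta/2}\Big]=\sum_{l\ge0}\chi_lz^{-b-l}.
\]
Apply \eqref{ibp}, coefficient by coefficient, to the vector field $\sum_j(z-\lambda_j)^{-1}\partial_{\lambda_j}$. With $\Sigma_a=\sum_j(z-\lambda_j)^{-a}$, the integrand is multiplied by $\Sigma_2+\frac\beta2\Sigma_1^2-b(z\Sigma_1-N)$. This gives
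\begin{equation}\label{loop}
\chi''+bz\chi'+b^2\chi=\frac\beta2\sum_i\frac{\partial_{E_i}\chi}{z-E_i}.
\end{equation}

The squared moduli of the first coordinates of the eigenvectors of $W$ have the Dirichlet law with parameters $\beta/2$, independently of the eigenvalues. So the conditional mean of $(z-W_{11})^{-b}$ is $\prod_j(z-\lambda_j)^{-\beta/2}$. In view of \eqref{shift}, the linear map
\[
z^{-b-l}\longmapsto e^{-by^2/2}\,\frac{(by)^l}{b(b+1)\cdots(b+l-1)}
\]
sends $\chi$ to $\xi$. It sends the left side of \eqref{loop} to $-by\,\partial_y\xi$. If a series without the term $l=0$ has image $y\phi$, then $z$ times that series has image $(1+y^2+b^{-1}y\partial_y)\phi$. Writing $y\phi_i$ for the image of $(z-E_i)^{-1}\partial_{E_i}\chi$, we obtain
\[
\partial_y\xi=-\frac1N\sum_i\phi_i,\qquad (1-E_iy+y^2+b^{-1}y\partial_y)\phi_i=\partial_{E_i}\xi .
\]
Now pass to the variable $q$. Put $w=q(1+q)$ and $\mathcal Tu=w\,\partial_q((1+q)^2u)$. The system becomes
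\begin{equation}\label{spike}
\partial_q\xi=-\hbar\sum_i\big(1+c\hbar^3\mathcal T-\hbar^2s_iw\big)^{-1}\partial_{s_i}\xi,\qquad \xi|_{q=0}=F_N .
\end{equation}

This is an identity of formal power series in $q$. The operator $1+c\hbar^3\mathcal T$ is triangular, with diagonal entries $1+c\hbar^3m$. Expanding the inverse in powers of $s_iw$ produces the operators $\ell_p$. Hence $\xi=\cR(q,\hbar)F_N$, where each coefficient of $q^m$ in $\cR$ is a combination of elements of $\cA$, rational in $\hbar$ and regular at $\hbar=0$. If we expand in $\hbar$ instead, induction shows that each coefficient of $\hbar^j$ is a polynomial in $q$. By Lemma \ref{lem:bounds} we may therefore put $q=-1$: we have $F_N^-=\cR(-1,\hbar)F_N$ to every order in $\hbar$, in the sense of $\cO$.

To compute the first terms, write $\cR=e^{-\hbar q\ell_0}\widetilde\cR$ and use $e^{u\ell_0}\ell_1e^{-u\ell_0}=\ell_1+u\ell_0$. Modulo $\hbar^6$, equation \eqref{spike} reads
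\[
-\partial_q\widetilde\cR=\hbar^3w\ell_1+\hbar^4\big(qw-2cq(1+q)^2\big)\ell_0+\hbar^5\big(w^2\ell_2+cq(1+q)^3\ell_0^2\big).
\]
Integrating over $[-1,0]$ gives, to the same order,
\[
\widetilde\cR(-1,\hbar)=1-\frac{\hbar^3}6\ell_1+\hbar^4\Big(\frac1{12}+\frac c6\Big)\ell_0+\hbar^5\Big(\frac{\ell_2}{30}-\frac{c\,\ell_0^2}{20}\Big).
\]
Finally, $W^-$ is $\sqrt{1-\hbar^3}$ times the Gaussian matrix of size $N-1$. So $F_{N-1}(s)=F_N^-(s')$, where $s'$ is an affine function of $s$ with coefficients analytic in $\hbar$. Modulo $\hbar^6$ we have $s'+\hbar=(1+\hbar^3/6)s-\hbar^4/4$. Affine substitutions preserve $\cA$, so Taylor's formula applies in the sense of $\cO$. It multiplies $\widetilde\cR(-1,\hbar)$ on the left by $1+\hbar^3\ell_1/6-\hbar^4\ell_0/4+\cdots$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
By Lemmas \ref{lem:bounds} and \ref{lem:rec}, $F_N=\cO(1)$ and $F_{N-1}-F_N=\cO(N^{-4/3})$. So every sequence $\cD F_N$ converges uniformly. Hence $\cD F$ exists and is bounded, and $F_N=F+\cO(\hbar)$.

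Suppose that $F_N$ has an expansion with remainder $\cO(\hbar^m)$. Insert it into the right side of Lemma \ref{lem:rec} and sum over all sizes larger than $N$. By the Euler--Maclaurin formula, for $j\ge4$ the sum $\sum_{N'>N}(N')^{-j/3}$ has an expansion in $\hbar$ with leading term $3\hbar^{j-3}/(j-3)$. We obtain an expansion of $F_N$ with remainder $\cO(\hbar^{m+1})$. So $F_N$ has a complete expansion. Its first coefficients are $\mathcal B_1=3\mathcal S_4$ and $\mathcal B_2=\frac32(\mathcal S_5+3\mathcal S_4^2)$, which gives \eqref{FN}.

By Lemma \ref{lem:vir}, each $A_\pi$ now has an expansion, possibly with negative powers of $\hbar$. By Lemma \ref{lem:bounds}, its terms with exponent less than $|\pi|$ vanish.

From \eqref{spike} we read off $A_{(1)}=\xi_1=-\hbar\ell_0F_N$ and
\[
A_{(1,1)}+A_{(2)}=\xi_2=\tfrac12\hbar^2\ell_0^2F_N+\cO(\hbar^3).
\]
If $Y$ is $y$ times the identity, then $\Xi(Y)=F_N(s-y\hbar^{-2})$. The coefficient of $y^2$ gives $NA_{(1)}+NA_{(2)}+N^2A_{(1,1)}=\frac12\hbar^{-4}\ell_0^2F_N$. These relations imply \eqref{Alow}.
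\end{proof}

\section{Proof of the Expansion for Wigner Matrices}

For an admissible operator $\cK$, acting on the matrix $Y$, put
\[
\cM_\pi(\cK)=\sum_{r<R}\frac1{r!}\,\cK^rp_\pi(Q)\big|_{Y=0}.
\]
Only finitely many of these numbers are nonzero, and $\cM_\emptyset=1$.

\begin{theoremA}
Let $H$ be truncated, and let $R,p_0$ be as in Theorem \ref{thm:smooth}. Then, uniformly in $s$,
\[
\Prob(\theta_i\le s_i,\ i\le k)=\sum_\pi\cM_\pi(\cK_H-\cK_W)\,A_\pi(s)+O(N^{-\Gamma}).
\]
\end{theoremA}

\begin{proof}
First let $s\in[-L,L]^k$ and $\bar\sigma=N^{-1/9}$. By Theorem \ref{thm:sharp}a), Theorem \ref{thm:smooth}a) and \eqref{shift}, the left side equals $\E[P\bar\Phi](W)+O(N^{-\Gamma})$. Here the weight $P$ represents $\sum_{r<R}(\cK_H-\cK_W)^r/r!$. It does not depend on $s$ or $M$, and $\E P=1$. For large $M$, Theorem \ref{thm:sharp}b) replaces $\bar\Phi$ by $\Phi_0$. By \eqref{Xi}, $\E[P\Phi_0]$ is the sum in the theorem.

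Taking $s=(L,\dots,L)$ and $s=(L,\dots,L,-L)$, we see that $-L<\theta_k\le\theta_1\le L$ with probability $1-O(N^{-\Gamma})$. So both sides change by $O(N^{-\Gamma})$ when a general $s$ is moved to the nearest point of $[-L,L]^k$.
\end{proof}

From now on $H$ satisfies (i)--(iii). Put $\alpha=4+2D$. Let $\cK$ be the admissible operator defined like $\cK_H-\cK_W$, but using only the cumulants of order less than $\alpha$. We take $R\ge3$ and $p_0\ge\alpha$.

\begin{lemma}\label{lem:paths}
If $\cK'$ is admissible and $0\le t\le1$, then $\cM_\pi(\cK+t\cK')=\cM_\pi(\cK)+O(t)$. Each $\cM_\pi(\cK)$ is a polynomial in $N^{-1/2}$ with bounded coefficients, which do not depend on $N$ in the i.i.d.\ case. Moreover,
\begin{align*}
\cM_{(1)}(\cK)&=\kappa_2+\kappa_4+\kappa_3N^{-1/2}+O(N^{-1}),\\
\cM_{(1,1)}(\cK)&=(\kappa_2+\kappa_4)^2+\kappa_2+2\kappa_4+O(N^{-1/2}).
\end{align*}
\end{lemma}

\begin{proof}
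Since $Q=Y+Y^2+\cdots$, the function $p_\pi(Q)$ is a sum over collections of closed paths, one for each trace. Applying a product of admissible operators at $Y=0$ divides the steps into groups, each lying on one nonoriented edge. A group of $p$ steps contributes $O(w_p)$. Here $p\ge2$ on a loop and $p\ge3$ on any other edge.

Consider a connected component of the union of the paths, with $v$ vertices. Its vertices can be labelled in $O(N^v)$ ways. Each loop contributes $O(N^{-1})$ and each other edge $O(N^{-3/2})$. If the component contains a cycle of length at least $3$, it has at least $v\ge3$ edges that are not loops, and its total is $O(N^{-3/2})$. Otherwise it is a tree with loops. Each edge of the tree is then traversed an even number of times and contributes $O(N^{-2})$. The total is $O(N^{2-v})$ for $v\ge2$ and $O(1)$ for $v=1$. So all terms are bounded, and the first assertion follows by multilinearity.

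For $\cK$, a group of $p$ steps contributes $N^{-p/2}$ times a bounded difference of cumulants. Each type of collection thus gives a power of $N^{-1/2}$ times a bounded average. In the i.i.d.\ case, each order pattern of the $v$ labels occurs $\binom Nv$ times with the same value. This proves the second assertion.

The same count shows that only three components can exceed $O(N^{-1})$:
\begin{itemize}
\item one loop traversed twice, of order $1$;
\item one loop traversed three times, of order $N^{-1/2}$;
\item one edge traversed four times, of order $1$.
\end{itemize}
For a single path they give $\kappa_2$, $\kappa_3N^{-1/2}$ and $\kappa_4+O(N^{-1})$. Two paths give, to leading order, $(\kappa_2+\kappa_4)^2$ when they are disjoint, $\kappa_2$ when they share a loop, and $2\kappa_4$ when they share an edge.
\end{proof}

\begin{proof}[Proof of the Main Result, part {\rm a)}]
Take
\[
\eps=\min\Big(\frac1{30},\ \frac1{7\alpha},\ \frac D{2\alpha}\Big),\qquad t=N^{-D+\alpha\eps},\qquad \Gamma=D+1 .
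\]
Then $t^2\le N^{-D}$ and $tN^{-1/7}\le N^{-D}$.

{\it The truncated matrix.} Call an entry of $H$ \emph{large} if its modulus exceeds $N^{-\eps}$. This has probability $O(tN^{-2})$. Let $\check H$ have the law of $H$ conditioned to have no large entry. By \eqref{tail}, the conditioning changes the mean and the second moments of each entry by $O(tN^{-2})$. Subtract the means, and restore the off-diagonal covariances by real linear maps $1+O(t/N)$. The resulting matrix $\tilde H$ is truncated.

The difference $\check H-\tilde H$ is the sum of two matrices. One is deterministic, with entries $O(tN^{-2})$. The other is $t/N$ times a matrix with independent, centered, bounded entries of variance $O(1/N)$. Such a matrix has norm $O_\prec(1)$ by the matrix Bernstein inequality \cite{Tr}. Thus
\begin{equation}\label{recenter}
|\theta_j(\check H)-\theta_j(\tilde H)|\prec tN^{-1/3}.
\end{equation}

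Integrating \eqref{tail} shows that the moments of order $p<\alpha$ of the entries of $\tilde H$ and $H$ differ by $O(tw_p)$. It also shows that $\E|\tilde h_{ij}|^p=O(tw_p)$ for $p\ge\alpha$. Hence $\cK_{\tilde H}-\cK_W=\cK+t\cK'$ with $\cK'$ admissible. Since $A_\pi=O(N^{-1/3})$ for $\pi\ne\emptyset$, Theorem A and Lemma \ref{lem:paths} give
\begin{equation}\label{almost}
\Prob(\theta_i\le s_i,\ i\le k)=\sum_\pi\cM_\pi(\cK)A_\pi(s)+O(N^{-D})
\end{equation}
for $\tilde H$. By Theorem A and the boundedness of $\ell_0A_\pi$, replacing $s$ by $s+u$ changes the distribution function of $\tilde H$ by $O(|u|+N^{-\Gamma})$. In view of \eqref{recenter}, formula \eqref{almost} also holds for $\check H$.

{\it The large entries.} We obtain $H$ from $\check H$ by overwriting an independent random set of entries with independent large values. The probability of two or more large entries is $O(t^2)$. The probability of an entry of modulus greater than $1/4$ is $O(N^{-D})$. There remains the case of exactly one large entry, of modulus at most $1/4$, which has probability $O(t)$.

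In this case $H=\check H+Y$, where $Y$ is supported on one entry and its transpose, and $\|Y\|\le1/2$. Let $|x|\le3L$ be at distance at least $N^{-1/6}$ from all $\theta_j(\tilde H)$, and put $E=2+N^{-2/3}x$. By \eqref{near}, the relevant block of the resolvent of $\tilde H$ at $E$ is $-1+o(1)$. So $E$ is not an eigenvalue of $\tilde H+uY$ for any $0\le u\le1$.

By continuity in $u$ and \eqref{count}, each $\theta_j(\tilde H)\in[-L,L]$ therefore moves by $O(L^3N^{-1/6})$ when $Y$ is added. Together with \eqref{recenter}, which also holds after adding $Y$, this shows that the conditional distribution function differs from that of $\check H$ by $O(N^{-1/7})$. The total contribution is $O(tN^{-1/7})$. So \eqref{almost} holds for $H$.

{\it The expansion.} Insert Theorem \ref{thm:gauss} and Lemma \ref{lem:paths} into \eqref{almost}. This gives an expansion in powers of $N^{-1/6}$ with terms of the required form. Up to terms of order $N^{-1}$ it equals
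\[
\Big[1-\big((\kappa_2+\kappa_4)\hbar+\kappa_3N^{-5/6}\big)\ell_0
+\frac{\hbar^2}2\big((\kappa_2+\kappa_4)^2+\kappa_2+2\kappa_4\big)\ell_0^2\Big]F_N .
\]
Now use \eqref{FN}, replace $s$ by $s+\mu\hbar$, and expand by Taylor's formula. Since $\mu=\kappa_2+\kappa_4-(c-1)/2$, the terms of order $\hbar$ cancel. We obtain \eqref{main} and \eqref{D45}.
\end{proof}

\begin{proof}[Proof of the Main Result, part {\rm b)}]
For $k=1$ and $\cD\in\cA$ we have $(\cD F)'=s^{-p}\ell_p\cD F$ for every $p$. So $(\cD F)'$ decays faster than any power of $s$. Subtracting \eqref{main} at $s=N^{2/3}$ from its limit as $s\to\infty$, we get $\Prob(\lambda_1>4)=O(N^{-D})$.

With probability tending to $1$, at least half of the indices $i$ satisfy $|h_{ii}|\le1$. If $|h_{ij}|>5$ for two such indices, then $\lambda_1>4$. By independence,
\[
\Prob(\lambda_1>4)\ge c\,\min\big(1,\ N^2\,\Prob(|x_{12}|>5\sqrt N)\big)
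\]
for some constant $c>0$. Therefore $\Prob(|x_{12}|>5\sqrt N)=O(N^{-2-D})$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
Suppose that the assertion fails. Then along a subsequence there are $u_N>0$ and $v_N$ such that, uniformly in $s$,
\[
F(u_Ns+v_N)=F(s)+N^{-2/3}\cD_4F(s)+o(N^{-2/3}).
\]
We may assume that the coefficient of $\ell_0^2$ in $\cD_4$ tends to a limit $a$. Clearly $(u_N,v_N)\to(1,0)$. Since $F'$ and $sF'$ are linearly independent, $u_N-1$ and $v_N$ are $O(N^{-2/3})$. Passing to a further subsequence, we find $u,v$ with
\[
aF''=(us+v-s^2/20)F'.
\]
If $a=0$, then $F'$ vanishes almost everywhere. If $a\ne0$, then $F'$ is a multiple of the exponential of a cubic polynomial. In neither case is $F'$ a probability density on $\mathbb R$.
\end{proof}

\end{document}
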